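\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,array}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tmix}{T_{\mathsf{mix}}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\wcp}{wp}

\title{Rapid Mixing from Local Shattering up to the Potts Uniqueness Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

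\begin{abstract}
We prove that Glauber dynamics for the ferromagnetic $q$-state Potts model mixes in polynomial time on every graph of maximum degree $\Delta$, at every inverse temperature below the uniqueness threshold $\beta_u(q,\Delta)$ of the $\Delta$-regular tree, provided that at least one of $q,\Delta\ge3$ exceeds an absolute constant. Only finitely many pairs $(q,\Delta)$ are excluded, and they do not depend on the distance to the threshold. Above $\beta_u$ the dynamics is known to be exponentially slow on random regular graphs, so the threshold is exact. In the same range, the Gibbs measure is unique on every infinite graph of maximum degree $\Delta$. The proof compares a colour class with an Ising model and expands that model around a supersolution of the tree recursion, so that every cycle contributes with a favourable sign.
\end{abstract}

\maketitle

\section{Introduction}

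A spin system on a graph $G=(V,E)$ gives each vertex a random colour from $[q]=\{1,\dots,q\}$, with probability proportional to a product of edge weights. The standard way to sample from such a distribution $\mu$ is \emph{Glauber dynamics}, which repeats two operations:
\begin{enumerate}
\item select a uniformly random vertex $v$;
\item redraw the colour of $v$ from $\mu$, given the current colours of the other vertices.
\end{enumerate}
The \emph{mixing time} $\tmix(\eps)$ is the number of steps needed, from the worst initial state, to come within total variation distance $\eps$ of $\mu$. A central problem is to find the exact range of parameters in which it is polynomial on all graphs of maximum degree $\Delta$.

For the main models with two colours, the answer is the uniqueness regime of the infinite $\Delta$-regular tree. Building on the work of Weitz \cite{Wei06}, Mossel and Sly \cite{MS13} proved this for the ferromagnetic Ising model without a field. For the hardcore model and other anti-ferromagnetic two-spin systems, it was proved by spectral independence \cite{ALO20,CLV20}. Feng, Guo, Yin and Zhang \cite{FGYZ21} and Chen, Galanis, \v{S}tefankovi\v{c} and Vigoda \cite{CGSV21} carried spectral independence to $q\ge3$, but exact thresholds have not followed. For proper colourings, the recent bound $(1+1/\e)\Delta$ of Yang \cite{Yan26} is still short of the conjectured $\Delta+2$.

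This paper concerns the other basic multi-spin system, the \emph{ferromagnetic Potts model}
\[
\mu_G(\sigma)\propto\exp\big(\beta\,|\{uv\in E:\sigma_u=\sigma_v\}|\big),\qquad \sigma\in[q]^V,\quad \beta>0 .
\]
Here too, rapid mixing on all graphs is expected throughout tree uniqueness \cite{BGP16,BGPZ26}. There are two obstacles. First, Weitz's reduction from graphs to trees is specific to two colours, and there are multi-spin systems for which the tree is not the worst graph \cite{Sly08}. Second, spectral independence must hold under every pinning. Pinned vertices act as an external field, and just below the Potts threshold a suitable field destroys uniqueness on the tree.

Our first contribution is a criterion for rapid mixing in which only \emph{distant} pinnings appear. Write $N_R(S)$ for the set of vertices within distance $R$ of $S$, and $\mu_G^\xi$ for $\mu_G$ conditioned on a partial colouring $\xi$.

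\begin{definition}[Worst-Case Probability]
Let $\cA$ be an event determined by the colours on a specified set $S\subseteq V$. Its \emph{worst-case probability at distance $R$} is
\[
\wcp_R(\cA)\triangleq\max\big\{\mu_G^\xi(\cA):\xi\in[q]^{V\setminus N_R(S)}\big\}.
\]
\end{definition}

Given $\sigma$, declare each monochromatic edge \emph{open} independently with probability $p=1-\e^{-\beta}$, as in the Edwards--Sokal coupling. The \emph{cluster} $\cC_v$ is the set of vertices joined to $v$ by open paths.

\begin{definition}[Local Shattering]\label{def:shatter}
The triple $(q,\beta,\Delta)$ is \emph{locally shattered} if there are constants $R,C,c>0$ with the following property. For every graph $G$ of maximum degree at most $\Delta$, every vertex $v$ and every integer $k\ge1$, there are at most $C^k$ events $\cA_i$, with weights $p_i\in[0,1]$, such that:
\begin{itemize}
\item $\cA_i$ is determined by the colours on a set $S_i\subseteq N_{Ck}(v)$ with $|S_i|\le Ck$;
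\item $\Pr\big[|\cC_v|\ge k\mid\sigma\big]\le\sum_i p_i\,\one[\sigma\in\cA_i]$ for every $\sigma$;
\item $\sum_i p_i\wcp_R(\cA_i)\le C\e^{-ck}$.
\end{itemize}
\end{definition}

In words, large clusters can be ruled out by a union bound, each term of which survives an arbitrary pinning at a constant distance.

\begin{theorem}\label{thm:general}
If $(q,\beta,\Delta)$ is locally shattered, then there is a constant $D=D(q,\beta,\Delta)$ such that, on every graph with $n\ge2$ vertices and maximum degree at most $\Delta$, Glauber dynamics for the Potts model satisfies
\[
\tmix(\eps)\le n^{D}\log(1/\eps)\qquad\text{for all }0<\eps\le 1/2 .
\]
\end{theorem}

\subsection{Application to the uniqueness regime}
For $q,\Delta\ge3$, the uniqueness threshold of the $\Delta$-regular tree \cite{Hag96,GSVY16} is
\begin{equation}\label{eq:betau}
\beta_u(q,\Delta)\triangleq\sup\{\beta>0: T(x)<x\text{ for all }x>1\},\qquad
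T(x)\triangleq\Big(\frac{\e^\beta x+q-1}{x+\e^\beta+q-2}\Big)^{\Delta-1}.
\end{equation}
For example, $\e^{\beta_u(q,3)}=1+2\sqrt{q-1}$. Our main result is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $N_0$ such that the following holds for all integers $q,\Delta\ge3$ with $\max\{q,\Delta\}\ge N_0$, and all $0<\beta<\beta_u(q,\Delta)$.
\begin{enumerate}
\item On every graph with $n\ge2$ vertices and maximum degree at most $\Delta$, Glauber dynamics for the Potts model has $\tmix(\eps)\le n^{D}\log(1/\eps)$ for $\eps\le1/2$, where $D=D(q,\beta,\Delta)$.
\item On every infinite graph of maximum degree at most $\Delta$, the Potts model has a unique Gibbs measure.
\end{enumerate}
\end{theorem}

The threshold cannot be raised. For all $q,\Delta\ge3$ and $\beta>\beta_u$, the mixing time on a random $\Delta$-regular graph is $\e^{\Omega(n)}$ with high probability \cite{CGG23}. So Theorem~\ref{thm:main} locates the worst-case mixing threshold exactly, for all but finitely many pairs $(q,\Delta)$. To our knowledge it was not previously known for any pair with $q,\Delta\ge3$.

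Table~\ref{table} lists the closest earlier results. Bordewich, Greenhill and Patel \cite{BGP16} found the threshold to leading order as $q\to\infty$. The full uniqueness regime was reached on random regular graphs, by Blanca and Gheissari \cite{BG21} for random-cluster dynamics and by Blanca, Gheissari, Park and Zhang \cite{BGPZ26} for Potts Glauber dynamics. The complete graph was treated by Cuff et al.\ \cite{CDL12}. For large $q$ and $\Delta$ there are also counting algorithms throughout uniqueness \cite{CDF22}, which do not use Glauber dynamics.

\begin{table}[h]
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|c|}
\hline
 & Regime & Graphs & Other requirement\\ \hline
\cite{BCC22} & $\beta<\max\{\frac2\Delta,\frac1\Delta\log\frac{q-1}{\Delta}\}$ & all & --\\ \hline
\cite{BGP16,BCC22} & $\beta\le(1-o_q(1))\frac{\log q}{\Delta-1}$ & all & $\Delta$ fixed, $q\to\infty$\\ \hline
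\cite{BGPZ26} & $\beta<\beta_u$ & random regular & --\\ \hline
This work & $\beta<\beta_u$ & all & $\max\{q,\Delta\}\ge N_0$\\ \hline
\end{tabular}
\vspace{3pt}
\caption{Polynomial mixing of Glauber dynamics for the ferromagnetic Potts model.}\label{table}
\end{table}

Several ingredients come from earlier work. Replacing all colours but one by a single averaged colour is the rank-two approximation of Bencs, Borb\'enyi and Csikv\'ari \cite{BBC23}. Our expansion is the loop series of Chertkov and Chernyak \cite{CC06}. Its positivity at fixed points whose magnetisations share a sign is due to Sudderth, Wainwright and Willsky \cite{SWW07}, and Pearce \cite{Pea81} used a similar positivity for mean-field bounds. Shattering into small clusters is central in \cite{BG21}, and nearly stationary distributions are studied through their local Gibbs property in \cite{LMR24}. What is new is the use of the expansion along a decreasing supersolution, which transfers the exact tree threshold to every graph, together with the route from local shattering to mixing.

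The result has two limitations. Finitely many pairs $(q,\Delta)$ remain open, and we have not computed $N_0$. Also, as in \cite{ALO20,FGYZ21}, the exponent $D$ deteriorates near the threshold; we do not prove $O(n\log n)$ mixing.

\section{Preliminaries}

\subsection{Graphs and pinnings}
Unless stated otherwise, graphs are finite and simple, with maximum degree at most $\Delta$, where $\Delta\ge3$. We write $\Gamma(u)$ for the neighbourhood of $u$, and use the abbreviations
\[
r\triangleq q-1,\qquad w\triangleq\e^\beta-1,\qquad b\triangleq q\e^{\beta\Delta},\qquad
\chi_u\triangleq\one[\sigma_u=1],\qquad s_u\triangleq2\chi_u-1 .
\]
Given the colours outside a set $S$, every colouring of $S$ has probability at least $b^{-|S|}$.

For $\Lambda\subseteq V$, a \emph{pinning} is a colouring $\xi$ of $V\setminus\Lambda$. The pinning in which all these vertices have colour $1$ is denoted $\one$. Expectations under $\mu_G$ and $\mu_G^\xi$ are written $\E_G$ and $\E^\xi$. For $\alpha\in\mathbb R_{\ge0}^\Lambda$, we write $\E^{\one,\alpha}$ for expectation under the distribution proportional to $\mu_G^{\one}(\sigma)\exp(\sum_u\alpha_u\chi_u)$.

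\subsection{Clusters and stochastic domination}
Let $\omega$ be the set of open edges. A cluster is \emph{free} if it contains no pinned vertex.

\begin{proposition}[{\cite[Section 1.4, Theorems 2.24 and 3.8]{Gri06}}]\label{prop:rc}
Let $\phi(\omega)\propto w^{|\omega|}q^{\#\{\text{free clusters}\}}$.
\begin{enumerate}
\item Under a pinning $\xi$, the law of $\omega$ is $\phi$ conditioned on the decreasing event that no cluster contains pinned vertices of two different colours. Given $\omega$, the free clusters have independent uniform colours.
\item Let $\eta'\le\eta$ be two assignments of states to the same set of edges, and let $\mathcal B$ be a decreasing event compatible with $\eta'$. Then $\phi(\cdot\mid\eta',\mathcal B)$ is stochastically dominated by $\phi(\cdot\mid\eta)$.
\end{enumerate}
\end{proposition}

Two consequences hold when nothing is pinned. Any two vertices agree with probability at least $1/q$. Also, given $\cC_v=S$ and its colour, the colouring of $V\setminus S$ has law $\mu_{G-S}$.

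\begin{proposition}[{Holley; \cite[Theorem 4.8]{GHM01}}]\label{prop:holley}
Let $\nu,\nu'$ be positive distributions on $\{\pm1\}^\Lambda$. Suppose that $\nu(s_u=1\mid s_{\Lambda\setminus u}=\eta)\le\nu'(s_u=1\mid s_{\Lambda\setminus u}=\eta')$ for all $u$ and all $\eta\le\eta'$. Then $\nu'$ stochastically dominates $\nu$.
\end{proposition}

\subsection{Conductance and mixing time}
The transition matrix $P$ of Glauber dynamics is reversible and positive semidefinite. Let
\[
Q(A)\triangleq\sum_{\sigma\in A,\,\sigma'\notin A}\mu_G(\sigma)P(\sigma,\sigma'),\qquad
\Phi\triangleq\min_{0<\mu_G(A)\le1/2}\frac{Q(A)}{\mu_G(A)} .
\]

\begin{proposition}[{\cite[Chapters 12 and 13]{LP17}}]\label{prop:cheeger}
With $\mu_{\min}=\min_\sigma\mu_G(\sigma)$, we have $\tmix(\eps)\le\big\lceil2\Phi^{-2}\log\frac1{\eps\mu_{\min}}\big\rceil$.
\end{proposition}

\section{Proof overview}

\subsection{Bottlenecks and an $L^1$ inequality}
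For $f:[q]^V\to\mathbb R$, define
\[
|\nabla f|(\sigma)\triangleq\sum_{v\in V}\max_{j\in[q]}\big|f(\sigma^{v\gets j})-f(\sigma)\big|,\qquad
\cD_G(f)\triangleq\E_G|\nabla f|,
\]
where $\sigma^{v\gets j}$ is $\sigma$ with $v$ recoloured $j$. If $f$ is a probability density and $\cD_G(f)$ is a sufficiently small inverse polynomial, then $f\mu_G$ is almost a Gibbs measure on every set of $O(\log n)$ vertices. Local shattering then forces its clusters to be small. We show that this already determines the measure.

\begin{lemma}\label{lem:L1}
Let $(q,\beta,\Delta)$ be locally shattered, with $c$ as in Definition~\ref{def:shatter}. There is a constant $K$ such that for every $n$-vertex graph $G$, every integer $k\ge1$ and every $f\ge0$,
\[
\E_G|f-\E_Gf|\le n\big(Kk\e^{-ck}\,\E_Gf+K^k\cD_G(f)\big).
\]
\end{lemma}

The error term is proportional to $\E_Gf$, so the lemma also applies to sets of exponentially small measure. It is proved in Section~\ref{sec:L1}.

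\subsection{Colour classes far from the boundary}
Define
\begin{equation}\label{eq:ah}
a\triangleq\frac{1+w}{1+w/r},\qquad 2h\triangleq\log r-\frac\Delta2\log a .
\end{equation}
For $q\ge3$ we have $1<a<r$. The next lemma is where the exact threshold enters. It holds for \emph{all} $q,\Delta\ge3$.

\begin{lemma}\label{lem:key}
Let $q,\Delta\ge3$ and $0<\beta<\beta_u$. Then $h>0$, and there is an integer $R_0=R_0(q,\beta,\Delta)$ with the following property. Let $S\subseteq V$ and $\Lambda\supseteq N_{R_0}(S)$. Let $\alpha,\theta$ be nonnegative vectors supported on $S$, with $\alpha_u+\theta_u\le2h$ for all $u$. Then
\[
\E^{\one,\alpha}\exp\Big(\sum_{u\in S}\theta_us_u\Big)\le1 .
\]
\end{lemma}

Thus a colour is exponentially unlikely to hold a clear majority on any set far from the boundary, whatever the shape of the set and however many short cycles surround it. The distance to the threshold affects only the radius $R_0$, while $h$ stays bounded away from zero as $\beta\uparrow\beta_u$. The rest of the argument can therefore afford losses. We prove Lemma~\ref{lem:key} in Section~\ref{sec:ising}, and deduce local shattering in Section~\ref{sec:app}.

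\subsection{Proof of the mixing criterion}
\begin{proof}[Proof of Theorem~\ref{thm:general}]
Choose $k=O(\log n)$ with $nKk\e^{-ck}\le1/2$. Let $f$ be the indicator of a set $A$ with $\mu_G(A)\le1/2$. Then $\E_G|f-\E_Gf|\ge\mu_G(A)$, so Lemma~\ref{lem:L1} gives $\cD_G(f)\ge\mu_G(A)/(2nK^k)$. Each single-vertex recolouring has transition probability at least $1/(nb)$. By reversibility, $\cD_G(f)\le2nb\,Q(A)$. Hence
\[
\Phi\ge\frac1{4n^2bK^k}=n^{-O(1)} .
\]
Since $\mu_{\min}\ge b^{-n}$, Proposition~\ref{prop:cheeger} completes the proof.
\end{proof}

\section{Clusters and Glauber dynamics}\label{sec:L1}

In this section we assume local shattering with constants $R,C,c$, and prove Lemma~\ref{lem:L1}. Throughout, $f\ge0$, and $K_1,K_2,K_3$ depend only on $q,\beta,\Delta$.

\subsection{Local changes}
For $S\subseteq V$, let $\osc_Sf(\sigma)$ be the largest difference between two values of $f$ on colourings that agree with $\sigma$ outside $S$. Any two such colourings are joined by a path of single-vertex changes inside $S$. So $\osc_Sf(\sigma)$ is at most the sum of $|\nabla f|$ over these colourings. Each of them has conditional probability at least $b^{-|S|}$, and therefore
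\begin{equation}\label{eq:osc}
\E_G[\osc_Sf]\le b^{|S|}\,\cD_G(f).
\end{equation}

\begin{lemma}\label{lem:tail}
For every vertex $v$, we have $\E_G\big[f(\sigma)\one[|\cC_v|\ge k]\big]\le C\e^{-ck}\E_Gf+K_1^k\cD_G(f)$.
\end{lemma}

\begin{proof}
Take the events $\cA_i$ of Definition~\ref{def:shatter} and put $\Lambda_i=N_R(S_i)$, so that $|\Lambda_i|\le Ck\Delta^{R+1}$. Pointwise, $f\le\E_G[f\mid\sigma_{V\setminus\Lambda_i}]+\osc_{\Lambda_i}f$. By \eqref{eq:osc},
\[
\E_G\big[f\,\one[\sigma\in\cA_i]\big]\le\wcp_R(\cA_i)\,\E_Gf+b^{|\Lambda_i|}\cD_G(f).
\]
Multiply by $p_i$ and sum over the at most $C^k$ values of $i$.
\end{proof}

\subsection{A coupling for edge deletion}
Deleting an edge cannot decrease the mean of $f$ by much. This one-sided bound is all we need.

\begin{lemma}\label{lem:edge}
For every edge $e$, we have $\E_{G-e}f\ge(1-2C\e^{-ck})\E_Gf-K_2^k\cD_G(f)$.
\end{lemma}

\begin{proof}
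Let $e=uv$. We couple $(\sigma,\omega)$ on $G$ with $(\sigma',\omega')$ on $G-e$. The law of $\omega'$ is that of $\omega$ conditioned on $e$ being closed. First reveal the state of $e$ in $\omega$. Then repeatedly reveal, in both configurations, a new edge that touches the explored part of the $\omega$-clusters of $u$ and $v$. By Proposition~\ref{prop:rc}(2), we can maintain $\omega'\subseteq\omega$ on the revealed edges.

When the process stops, it has found $W=\cC_u\cup\cC_v$, and all edges leaving $W$ are closed in both configurations. The two conditional laws outside $W$ coincide, so we may take $\sigma'=\sigma$ there.

Let $\mathcal W$ be the family of connected vertex sets of $G$ that contain $u$ and have size less than $2k$. Each is the range of a walk from $u$ of length at most $4k$, so $|\mathcal W|\le\Delta^{4k+1}$. Since $f\ge0$,
\[
f(\sigma')\ge f(\sigma)\big(1-\one[|\cC_u|\ge k]-\one[|\cC_v|\ge k]\big)-\sum_{S\in\mathcal W}\osc_Sf(\sigma).
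\]
Take expectations, and apply Lemma~\ref{lem:tail} and \eqref{eq:osc}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:L1}}
Fix a vertex $v$, and let $Y=(\cC_v,\sigma_v)$ and $\eta=2C\e^{-ck}$. We first show that
\begin{equation}\label{eq:onecluster}
\E_G\big|\E_G[f\mid Y]-\E_Gf\big|\le4\Delta k\eta\,\E_Gf+2K_3^k\cD_G(f).
\end{equation}
The left side is at most $2\E_Gf$, so we may assume $\eta\le1$.

Consider a value $Y=(S,j)$ with $|S|<k$. Delete the at most $\Delta k$ edges meeting $S$, one at a time, and call the final graph $G'$. Every graph $H$ in this sequence satisfies $\mu_H\le\e^{\beta\Delta k}\mu_G$ pointwise, so $\cD_H(f)\le\e^{\beta\Delta k}\cD_G(f)$. Iterating Lemma~\ref{lem:edge} gives
\[
\E_{G'}f\ge(1-\Delta k\eta)\E_Gf-\Delta k\,K_2^k\e^{\beta\Delta k}\cD_G(f).
\]
The colouring of $V\setminus S$ has law $\mu_{G-S}$ both under $\mu_{G'}$ and given $Y$. By \eqref{eq:osc},
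\[
\E_G[f\mid Y]\ge\E_{G'}f-\E_{G'}[\osc_Sf]\ge(1-\Delta k\eta)\E_Gf-K_3^k\cD_G(f).
\]
If $|S|\ge k$, we use only $\E_G[f\mid Y]\ge0$. This case has probability at most $\eta$, by Lemma~\ref{lem:tail} applied to the constant function $1$. A random variable of mean zero has absolute mean equal to twice the mean of its negative part. This proves \eqref{eq:onecluster}.

Choose $K$ so that the right side of \eqref{eq:onecluster} is at most $Kk\e^{-ck}\E_Gf+K^k\cD_G(f)$. We now induct on $n$; the case $n=0$ is trivial. Given $Y=(S,j)$, apply the induction hypothesis on $G-S$ to the function obtained from $f$ by colouring all of $S$ with $j$. Its gradient is bounded by that of $f$, so
\[
\E_G\Big[\big|f-\E_G[f\mid Y]\big|\;\Big|\;Y\Big]\le(n-1)\Big(Kk\e^{-ck}\E_G[f\mid Y]+K^k\E_G\big[|\nabla f|\mid Y\big]\Big).
\]
Averaging over $Y$ and adding \eqref{eq:onecluster} proves the lemma. \qed

\section{Analysis of colour classes}\label{sec:ising}

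\subsection{The worst pinning}
The first lemma explains why it is enough to study the pinning $\one$.

\begin{lemma}\label{lem:worst}
For every pinning $\xi$ and every $\alpha\in\mathbb R_{\ge0}^\Lambda$, we have $\E^\xi\e^{\sum_u\alpha_u\chi_u}\le\E^{\one}\e^{\sum_u\alpha_u\chi_u}$.
\end{lemma}

\begin{proof}
For a cluster $U$, let $z_U=\exp(\sum_{u\in U\cap\Lambda}\alpha_u)\ge1$. Given $\omega$, the conditional expectation of the exponential is at most
\[
F(\omega)=\prod_{U\text{ not free}}z_U\prod_{U\text{ free}}\frac{z_U+r}{q},
\]
with equality when $\xi=\one$. The function $F$ is increasing in $\omega$, because $z\ge(z+r)/q$ and
\[
q(zz'+r)-(z+r)(z'+r)=r(z-1)(z'-1)\ge0\qquad\text{for }z,z'\ge1 .
\]
By Proposition~\ref{prop:rc}, the law of $\omega$ under $\one$ dominates its law under $\xi$.
\end{proof}

\subsection{Comparison with an Ising model}
Define $J>0$ by $\e^{4J}=(1+w)(1+w/r)$. Let $\nu^\alpha$ be the Ising distribution on $\{\pm1\}^\Lambda$ given by
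\[
\nu^\alpha(s)\propto\exp\Big(J\sum_{uv\in E}s_us_v+\sum_{u\in\Lambda}\big(\tfrac{\alpha_u}2-h\big)s_u\Big),\qquad s\equiv+1\text{ outside }\Lambda .
\]

\begin{lemma}\label{lem:dom}
The law of $(s_u)_{u\in\Lambda}$ under $\E^{\one,\alpha}$ is stochastically dominated by $\nu^\alpha$.
\end{lemma}

\begin{proof}
Let $Z_r(U)$ be the partition function of the $r$-colour Potts model on $G[U]$, with nothing pinned. Adding an edge to a graph multiplies its $r$-colour partition function by $1+w\Pr[\text{the endpoints agree}]$, which is at least $1+w/r$.

Fix $u\in\Lambda$ of degree $d$, and condition on all the other signs. Let $U$ be the set of other vertices with sign $-1$, and suppose $u$ has $m$ neighbours with sign $+1$. Then $Z_r(U\cup\{u\})\ge r(1+w/r)^{d-m}Z_r(U)$. So the log-odds of $s_u=+1$ are at most
\begin{align*}
\alpha_u+m\log(1+w)-(d-m)\log(1+w/r)-\log r
&=\alpha_u+2J(2m-d)+\tfrac d2\log a-\log r\\
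&\le\alpha_u+2J(2m-d)-2h .
\end{align*}
The last expression is the log-odds under $\nu^\alpha$, and it increases with $m$. Apply Proposition~\ref{prop:holley}.
\end{proof}

The Ising message function is
\[
g(H)\triangleq\frac12\log\frac{\e^{2J+2H}+1}{\e^{2H}+\e^{2J}} .
\]
It is increasing, with $g(0)=0$ and $g<J$. In these coordinates, tree uniqueness gives a uniform downward drift.

\begin{lemma}\label{lem:drift}
If $\beta<\beta_u$, then there is $\delta>0$ such that
\begin{equation}\label{eq:drift}
-h+(\Delta-1)g(H)\le H-\delta\qquad\text{for all }H\ge0 .
\end{equation}
In particular, $h>0$.
\end{lemma}

\begin{proof}
For fixed $x>1$, the value $T(x)$ increases with $\beta$. So \eqref{eq:betau} gives $T(x)<x$ for all $x>1$. For $H\ge0$, put $x=r\e^{2H}/\sqrt a$, which exceeds $1$. Since $\e^{2J}=(1+w)/\sqrt a$, substitution gives
\[
\e^{2g(H)}=\frac1{\sqrt a}\cdot\frac{(1+w)x+r}{x+w+r},
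\qquad\text{and hence}\qquad
\e^{2(-h+(\Delta-1)g(H)-H)}=\frac{T(x)}x<1 .
\]
The function $-h+(\Delta-1)g(H)-H$ is thus negative on $[0,\infty)$. It is continuous and tends to $-\infty$, so it is at most some $-\delta<0$. Taking $H=0$ gives $h>0$.
\end{proof}

\subsection{A positive expansion}
We need one identity for edges and one inequality for vertices.

\begin{lemma}\label{lem:edgeid}
For $H,H'\ge0$, let $m=\tanh(H+g(H'))$ and $m'=\tanh(H'+g(H))$. There are $c_1>0$ and $c_2\ge0$ such that
\[
\e^{Jss'}=c_1\,\e^{g(H')s+g(H)s'}\big(1+c_2(m-s)(m'-s')\big)\qquad\text{for }s,s'\in\{\pm1\}.
\]
\end{lemma}

\begin{proof}
Let $\pi(s,s')\propto\e^{Jss'+Hs+H's'}$. Its marginals are proportional to $\e^{(H+g(H'))s}$ and $\e^{(H'+g(H))s'}$, so they have means $m$ and $m'$. For any two signs, the joint law divided by the product of the marginals equals
\[
1+\frac{\mathrm{Cov}(s,s')}{(1-m^2)(1-m'^2)}(m-s)(m'-s').
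\]
The covariance is nonnegative because $J>0$. Rearranging gives the identity.
\end{proof}

\begin{lemma}\label{lem:vertex}
If $m_1,\dots,m_d\in[0,1]$ are all at least $\tanh t$, then $\sum_{s=\pm1}\e^{ts}\prod_{i=1}^d(m_i-s)\ge0$.
\end{lemma}

\begin{proof}
The case $d=0$ is clear. Otherwise, $m_1\ge\tanh t$ gives $\e^{-t}(1+m_1)\ge\e^t(1-m_1)$, and $1+m_i\ge1-m_i$ for the other indices. So the term $s=-1$ is at least the absolute value of the term $s=+1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Take $\delta$ from Lemma~\ref{lem:drift}, and an integer $R_0\ge2$ with $\delta(R_0-1)\ge\Delta J$. By Lemma~\ref{lem:dom}, it suffices to prove the inequality under $\nu^\alpha$. For $u\in\Lambda$, set
\[
H_u\triangleq\delta\cdot\max\big\{0,\ \min\{\dist(u,S),R_0\}-1\big\}.
\]
Apply Lemma~\ref{lem:edgeid} with parameters $(H_u,H_v)$ to every edge $uv$ inside $\Lambda$. This gives
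\begin{equation}\label{eq:loop}
\nu^\alpha(s)\propto\prod_{u\in\Lambda}\e^{t_us_u}\prod_{uv\in E(G[\Lambda])}\big(1+c_{uv}(m_{uv}-s_u)(m_{vu}-s_v)\big),
\end{equation}
where $c_{uv}\ge0$, $m_{uv}=\tanh(H_u+g(H_v))\ge0$, and
\[
t_u=\frac{\alpha_u}2-h+J\,|\Gamma(u)\setminus\Lambda|+\sum_{v\in\Gamma(u)\cap\Lambda}g(H_v).
\]

Suppose $u\in\Lambda\setminus S$, so $\alpha_u=0$. We claim that $m_{uv}\ge\tanh t_u$ for each $v\in\Gamma(u)\cap\Lambda$. If $u$ has a pinned neighbour, then $\dist(u,S)\ge R_0$, and $t_u\le\Delta J\le H_u$. Otherwise, every neighbour $v'$ has $H_{v'}\le H_u+\delta$, and \eqref{eq:drift} gives
\[
t_u-g(H_v)\le-h+(\Delta-1)g(H_u+\delta)\le H_u .
\]
This proves the claim.

Suppose instead that $u\in S$. Then $u$ has no pinned neighbour, and $H$ vanishes at $u$ and on $\Gamma(u)$. So all $m_{uv}$ are zero, and $t_u=-y_u$, where $y_u=h-\alpha_u/2\ge0$.

Now expand the edge product in \eqref{eq:loop} and sum over the signs in $\Lambda\setminus S$. Each term factorises over vertices, and by Lemma~\ref{lem:vertex} each vertex outside $S$ contributes a nonnegative factor. Hence the marginal of $\nu^\alpha$ on $S$ is proportional to
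\[
\exp\Big(-\sum_{u\in S}y_us_u\Big)\sum_{A\subseteq S}c_A\prod_{u\in A}(-s_u),\qquad\text{with all }c_A\ge0 .
\]
It follows that the expectation of $\exp(\sum_u\theta_us_u)$ is $Z(y-\theta)/Z(y)$, where
\[
Z(y)=\sum_{A\subseteq S}c_A\prod_{u\in A}\sinh y_u\prod_{u\in S\setminus A}\cosh y_u .
\]
The hypothesis $0\le\theta_u\le2h-\alpha_u$ says that $|y_u-\theta_u|\le y_u$. Comparing term by term gives $Z(y-\theta)\le Z(y)$.
\end{proof}

\section{Rapid mixing in the uniqueness regime}\label{sec:app}

For a vertex $u$, define the excess of colour $1$ in its neighbourhood by
\[
x_u\triangleq\frac1\Delta\sum_{v\in\Gamma(u)}\Big(\chi_v-\frac1q\Big).
\]
Given a threshold $\tau\in(0,\infty]$, call $u$ \emph{heavy} if $x_u>\tau$ and \emph{light} otherwise. A vertex set is \emph{separated} if its pairwise distances are at least $3$. Let $\cA_{A,B}$ be the event that all vertices of $A$ are light and have colour $1$, and all vertices of $B$ are heavy. It is determined by the colours on $N_1(A\cup B)$.

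\begin{condition}\label{cond}
There are $\tau$, $R$ and $\rho,\zeta\in[0,1]$ with $\Delta p\rho+\Delta^7\zeta<1$ such that, in every graph, for every set $A$ and every separated set $B$,
\[
\wcp_R(\cA_{A,B})\le\rho^{|A|}\zeta^{|B|}.
\]
\end{condition}

\begin{theorem}\label{thm:cond}
Condition~\ref{cond} implies that $(q,\beta,\Delta)$ is locally shattered.
\end{theorem}

\begin{lemma}\label{lem:largeq}
There is an absolute constant $q_0$ such that Condition~\ref{cond} holds for all $q\ge q_0$, $\Delta\ge3$ and $0<\beta<\beta_u$.
\end{lemma}

\begin{lemma}\label{lem:largeD}
For every $q\ge3$ there is $\Delta_0(q)$ such that Condition~\ref{cond} holds for all $\Delta\ge\Delta_0(q)$ and $0<\beta<\beta_u$.
\end{lemma}

We first deduce the main theorem, and then prove these three statements.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N_0$ be the maximum of $q_0$ and the numbers $\Delta_0(q)$ for $3\le q<q_0$. The three statements above give local shattering, so part (1) follows from Theorem~\ref{thm:general}.

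For part (2), let $A$ be a finite set of vertices in an infinite graph. Let $\Lambda=N_m(A)$, where $m\ge(C+1)k+R$, and work in the finite graph induced by $N_{m+1}(A)$. For $v\in A$, the sets $N_R(S_i)$ of Definition~\ref{def:shatter} lie inside $\Lambda$. So under the pinning $\one$, an open path joins $A$ to a pinned vertex with probability at most $|A|C\e^{-ck}$.

Let $\xi$ be any other pinning. Explore the clusters of the pinned vertices under $\one$, as in Lemma~\ref{lem:edge}. By Proposition~\ref{prop:rc}, we can keep the configuration under $\xi$ below the explored one, and make the two colourings agree outside these clusters. The marginals on $A$ are therefore within total variation distance $|A|C\e^{-ck}$. Letting $k\to\infty$ shows that all Gibbs measures agree on $A$.
\end{proof}

\subsection{Counting witnesses}
Condition~\ref{cond} is strong enough for a union bound over paths, but not over all trees. We therefore use trees with few leaves.

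\begin{proof}[Proof of Theorem~\ref{thm:cond}]
Let $M=\Delta^3$, which bounds the size of any $N_2(u)$. Choose an integer $L\ge2$ so large that
\[
\varrho\triangleq(\e^2L^2M)^{1/L}\,(\Delta p\rho+\Delta^7\zeta)<1,
\]
and put $c_0=M^{-1}(M\Delta)^{-2L-1}$. For $k<2/c_0$, the certain event satisfies Definition~\ref{def:shatter} once $C$ is large. So assume $k\ge2/c_0$. We treat the case that $\cC_v$ has colour $1$. The other colours are symmetric and cost a factor $q$.

\emph{Witnesses.} A witness is a rooted plane tree with $m$ edges, where $c_0k\le m<k$, and with at most $m/L$ leaves. It carries the following labels.
\begin{itemize}
\item Each node has a type, light or heavy, and a centre $z\in V$. The centres are distinct, and the heavy centres form a separated set.
\item The territory of a node is $\{z\}$ if it is light and $N_2(z)$ if it is heavy. The territory of the root contains $v$.
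\item The tree edges are labelled by distinct edges of $G$, each joining the territories of the two corresponding nodes.
\end{itemize}
Let $A$ and $B$ be the sets of light and heavy centres. The witness \emph{occurs} if $\cA_{A,B}$ holds and its $m$ edges are open. Given $\sigma$, this has probability at most $p^m\one[\sigma\in\cA_{A,B}]$.

\emph{A large cluster contains a witness.} Suppose $|\cC_v|\ge k$. Take a set $U\ni v$ of $k$ vertices that is connected by open edges. Take a maximal separated set of heavy vertices of $U$. Group each heavy vertex of $U$ with a member of this set within distance $2$, and regard each group as a heavy node centred at that member. Regard each light vertex of $U$ as a light node.

There are between $k/M$ and $k$ nodes, and the open edges connect them. Fix a spanning tree on the nodes; its degrees are at most $M\Delta$. Take a maximal set $X$ of nodes that includes the node containing $v$ and has pairwise tree distances greater than $2L$. By maximality, $|X|\ge c_0k\ge2$. The smallest subtree containing $X$ has all its leaves in $X$. It has at least $L|X|$ edges, because the balls of radius $L$ around the members of $X$ are disjoint and each contains $L$ of its edges. This subtree is a witness that occurs.

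\emph{The union bound.} Fix the plane tree and the types. The root has at most $M$ possible centres. Moving away from the root, each tree edge has at most $\Delta$ possible labels if the parent is light, and at most $M\Delta$ if the parent is heavy. The centre of the child is then determined if the child is light, and has at most $M$ choices if it is heavy.

The number of tree edges with a heavy parent is at most the number of heavy non-root nodes plus the number of leaves. So, apart from a factor $M^{1+m/L}$, each non-root node contributes at most $\Delta p\rho$ to the sum of $p^m\rho^{|A|}\zeta^{|B|}$ if it is light, and at most $\Delta M^2\zeta$ if it is heavy. Summing over the types gives at most
\[
2M^{1+m/L}(\Delta p\rho+\Delta^7\zeta)^m .
\]
There are $\frac1m\binom mj\binom m{j-1}$ rooted plane trees with $m$ edges and $j$ leaves. The number with $j\le m/L$ is thus at most $\big(\sum_{j\le m/L}\binom mj\big)^2\le(\e L)^{2m/L}$. Altogether,
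\[
\sum_{\text{witnesses}}p^m\wcp_R(\cA_{A,B})\le2M\sum_{m\ge c_0k}\varrho^m,
\]
which decays exponentially in $k$. The same count without weights shows that there are $\e^{O(k)}$ witnesses. Finally, $N_1(A\cup B)$ has at most $(\Delta+1)k$ vertices, all within distance $8k$ of $v$.
\end{proof}

\subsection{Verifying the condition for many colours}
Since $T(1)=1$, the assumption $\beta<\beta_u$ implies $T'(1)=(\Delta-1)w/(q+w)\le1$. That is,
\begin{equation}\label{eq:w}
\beta\le w\le\frac q{\Delta-2}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:largeq}]
Take $\tau=\infty$, $\zeta=0$ and $R=R_0$, so that no vertex is heavy. Apply Lemma~\ref{lem:key} with $\alpha=0$ and $\theta=2h$ on $A$. By Lemma~\ref{lem:worst} and Markov's inequality, all of $A$ has colour $1$ with worst-case probability at most $\e^{-2h|A|}$. So we may take $\rho=\e^{-2h}=a^{\Delta/2}/r$. It remains to show that $\Delta p\rho<1$.

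For $r\ge4$, \eqref{eq:w} gives $w\le r+1\le r(r-2)$. This implies $(1+w/r)^2\le1+w$, that is, $\beta\le2\log a$. Now evaluate the tree recursion at $x=19r$. By the AM--GM inequality,
\[
T(19r)^{1/(\Delta-1)}=\frac{r(19\e^\beta+1)}{20r+w}\ge a\cdot\frac{19+\e^{-\beta}}{20}\ge a\,\e^{-\beta/20}\ge a^{9/10}.
\]
Since $T(19r)<19r$ and $\Delta\le\frac32(\Delta-1)$, we obtain $\Delta\log a\le\frac53\log(19r)$. As $p\le\beta$,
\[
\Delta p\rho\le\frac{10}3\log(19r)\cdot\frac{(19r)^{5/6}}r .
\]
The right side does not depend on $\Delta$ or $\beta$, and tends to $0$ as $r\to\infty$.
\end{proof}

\subsection{Verifying the condition for large degree}
Fix $q\ge3$. Here ``large $\Delta$'' means larger than a constant that may depend on $q$ and on the parameter $\eps$ below, but not on $\beta\in(0,\beta_u)$. Lemma~\ref{lem:key} brings the local density of a colour down to about $1/2$. A mean-field iteration will bring it down to about $1/q$.

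Define
\[
\varphi(y)\triangleq\frac1{1+r\e^{-y}}-\frac1q,\qquad
\gamma\triangleq\frac{\beta\Delta q}r,\qquad
y_*\triangleq\log r,\qquad
x_*\triangleq\varphi(y_*)=\frac12-\frac1q .
\]
The function $\varphi$ is increasing and $1$-Lipschitz, vanishes at $0$, and is strictly convex on $[0,y_*]$.

Let $\pi_u$ be the conditional probability that an unpinned vertex $u$ has colour $1$, given all other colours, in the presence of a field $\alpha$. Suppose $u$ has $d$ neighbours, of which $m$ have colour $1$. By convexity, the other colours have total weight at least $r\e^{\beta(d-m)/r}$. Hence
\begin{equation}\label{eq:pi}
\pi_u-\frac1q\le\varphi(\gamma x_u+\alpha_u).
\end{equation}

\begin{lemma}\label{lem:slope}
There is $\lambda=\lambda(q)\in(0,1)$ such that, for large $\Delta$,
\[
\varphi(\gamma x)\le\lambda\max\{x,0\}\ \text{ for all }x\le x_*/\lambda,\qquad
\Delta p\le\lambda q,\qquad
h\ge\frac{1-\lambda}4 .
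\]
\end{lemma}

\begin{proof}
Strict convexity gives $\varphi'(y_*)>x_*/y_*$. So there is $y>y_*$, depending only on $q$, with $\varphi(y)/y>x_*/y_*$. By \eqref{eq:w},
\[
y>\log T(\e^y)=(\Delta-1)\log\Big(1+\frac{w(\e^y-1)}{\e^y+r+w}\Big)=\big(1+O_q(1/\Delta)\big)\gamma\varphi(y).
\]
Hence $\gamma x_*\le\lambda y_*$ for some $\lambda=\lambda(q)<1$ and all large $\Delta$.

For $0\le x\le x_*/\lambda$ we have $\gamma x\le y_*$, so convexity gives $\varphi(\gamma x)\le\gamma x\,x_*/y_*\le\lambda x$. For $x<0$ we have $\varphi(\gamma x)<0$. Next, $\Delta p/q\le\beta\Delta/q=\gamma\varphi'(0)\le\lambda$. Finally, $1+w/r\ge\e^{\beta/r}$ gives $\frac\Delta2\log a\le\frac{\beta\Delta(r-1)}{2r}=\gamma x_*$. Therefore $2h\ge(1-\lambda)\log r\ge(1-\lambda)/2$.
\end{proof}

\begin{lemma}\label{lem:mgf}
Let $0<\eps\le1$ and $\kappa=\eps(1-\lambda)/4$. For large $\Delta$ and every $\beta\in(0,\beta_u)$, there is $R$ such that, for all $S$, all $\Lambda\supseteq N_R(S)$ and all pinnings $\xi$,
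\[
\E^\xi\exp\Big(\kappa\sum_{u\in S}\big(\chi_u-\tfrac1q\big)\Big)\le\e^{\kappa\eps|S|}.
\]
\end{lemma}

\begin{proof}
Choose an integer $\ell$ with $\lambda^\ell\le\eps/2$, and let $R=R_0+\ell$. By Lemma~\ref{lem:worst} we may take $\xi=\one$. For $0\le t\le\kappa$, let $\alpha$ equal $t$ on $S$ and $0$ elsewhere, and write $\E,\Pr$ for the resulting measure $\E^{\one,\alpha}$. We have
\[
\frac{d}{dt}\log\E^{\one}\exp\Big(t\sum_{u\in S}\big(\chi_u-\tfrac1q\big)\Big)=\sum_{u\in S}\Big(\E\pi_u-\frac1q\Big).
\]
Writing $z_+=\max\{z,0\}$, it therefore suffices to prove $z_0\le\eps$, where
\[
z_j\triangleq\max_{u\in N_j(S)}\E\big(\pi_u-\tfrac1q\big)_+ .
\]

Let $j<\ell$ and $u\in N_j(S)$. Apply Lemma~\ref{lem:key} to the set $N_\ell(S)$, with $\theta=\kappa$ on $\Gamma(u)$ and $0$ elsewhere. This is allowed because $\kappa\le h$. Since $\sum_{v\in\Gamma(u)}s_v\ge2\Delta(x_u-x_*)$, Markov's inequality gives
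\begin{equation}\label{eq:majority}
\Pr[x_u>x_*/\lambda]\le\exp\big(-2\kappa\Delta x_*(\lambda^{-1}-1)\big).
\end{equation}

Next we use a variance bound of the kind in \cite{Cha07}. Let $Y_u=\frac1\Delta\sum_{v\in\Gamma(u)}(\chi_v-\pi_v)$. Given all colours other than $\sigma_v$, the variable $\chi_v-\pi_v$ has mean zero. For $v'\ne v$, changing $\sigma_v$ changes $\chi_{v'}-\pi_{v'}$ by at most $\beta$. So every cross term has expectation at most $\beta$, and by \eqref{eq:w},
\begin{equation}\label{eq:variance}
\E Y_u^2\le\frac1\Delta+\beta=O_q(1/\Delta).
\end{equation}

Now $x_u=Y_u+\frac1\Delta\sum_{v\in\Gamma(u)}(\pi_v-\frac1q)$, so $\E(x_u)_+\le\E|Y_u|+z_{j+1}$. By \eqref{eq:pi} and Lemma~\ref{lem:slope},
\[
\big(\pi_u-\tfrac1q\big)_+\le\lambda(x_u)_++\one[x_u>x_*/\lambda]+\kappa .
\]
For large $\Delta$, \eqref{eq:majority} and \eqref{eq:variance} then give $z_j\le\lambda z_{j+1}+2\kappa$. Since $z_\ell\le1$, we conclude that $z_0\le\lambda^\ell+2\kappa/(1-\lambda)\le\eps$.
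\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:largeD}]
Choose $\eps=\eps(q)\in(0,x_*/2]$ so small that $\rho\triangleq(\frac1q+2\eps)^{1-\eps}$ satisfies $\lambda q\rho\le(1+\lambda)/2$. Set $\tau=2\eps$, and take $\kappa$ and $R$ from Lemma~\ref{lem:mgf}. Fix a pinning $\xi$ outside $N_R(N_1(A\cup B))$. We bound $\mu_G^\xi(\cA_{A,B})$ in two ways.

First, the neighbourhoods of the vertices of $B$ are disjoint. Their union $S$ has size at most $\Delta|B|$. If all of $B$ is heavy, then $\sum_{u\in S}(\chi_u-\frac1q)\ge2\eps\Delta|B|$. By Lemma~\ref{lem:mgf},
\begin{equation}\label{eq:heavy}
\mu_G^\xi(\cA_{A,B})\le\e^{-\kappa\eps\Delta|B|}.
\end{equation}

Second, for $A'\subseteq A$ let $\mathcal L_{A'}$ be the event that all of $A$ is light and all of $A'$ has colour $1$. Take $u\in A'$ and condition on all colours other than $\sigma_u$. Suppose that colouring $u$ with $1$ gives a configuration in $\mathcal L_{A'}$. Then $u$ is light, so $\pi_u\le\frac1q+2\eps$ by \eqref{eq:pi} and Lemma~\ref{lem:slope}. Moreover, every colour at $u$ gives a configuration in $\mathcal L_{A'\setminus\{u\}}$, because removing colour $1$ from $u$ makes no vertex heavy. Hence $\mu_G^\xi(\mathcal L_{A'})\le(\frac1q+2\eps)\mu_G^\xi(\mathcal L_{A'\setminus\{u\}})$, and by induction
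\begin{equation}\label{eq:light}
\mu_G^\xi(\cA_{A,B})\le\big(\tfrac1q+2\eps\big)^{|A|}.
\end{equation}

The geometric mean of \eqref{eq:heavy} and \eqref{eq:light}, with weights $\eps$ and $1-\eps$, is $\rho^{|A|}\zeta^{|B|}$, where $\zeta=\e^{-\kappa\eps^2\Delta}$. By Lemma~\ref{lem:slope},
\[
\Delta p\rho+\Delta^7\zeta\le\frac{1+\lambda}2+\Delta^7\e^{-\kappa\eps^2\Delta},
\]
which is less than $1$ for large $\Delta$.
\end{proof}

\subsection{Limits of the colour class bound}
Theorem~\ref{thm:general} and Lemma~\ref{lem:key} hold for all $q,\Delta\ge3$. The assumption $\max\{q,\Delta\}\ge N_0$ is used only to pass from ``no colour holds a majority'' to ``clusters are small''. The expansion of Section~\ref{sec:ising} does not provide this step, because Lemma~\ref{lem:vertex} needs nonnegative magnetisations. For small parameters the bound on a colour class is also too weak to use directly. For instance, at $q=\Delta=3$ and $\beta=\beta_u$ we have $\e^{-2h}>0.99$. A proof of local shattering for the finitely many remaining pairs would extend Theorem~\ref{thm:main} to all $q,\Delta\ge3$.

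\begin{thebibliography}{BGPZ26}

\bibitem[ALO20]{ALO20} N. Anari, K. Liu, and S. Oveis Gharan. Spectral independence in high-dimensional expanders and applications to the hardcore model. In \emph{FOCS}, 2020.

\bibitem[BBC23]{BBC23} F. Bencs, M. Borb\'enyi, and P. Csikv\'ari. Random cluster model on regular graphs. \emph{Comm. Math. Phys.}, 399, 2023.

\bibitem[BCC+22]{BCC22} A. Blanca, P. Caputo, Z. Chen, D. Parisi, D. \v{S}tefankovi\v{c}, and E. Vigoda. On mixing of Markov chains: coupling, spectral independence, and entropy factorization. \emph{Electron. J. Probab.}, 27, 2022.

\bibitem[BG21]{BG21} A. Blanca and R. Gheissari. Random-cluster dynamics on random regular graphs in tree uniqueness. \emph{Comm. Math. Phys.}, 386, 2021.

\bibitem[BGP16]{BGP16} M. Bordewich, C. Greenhill, and V. Patel. Mixing of the Glauber dynamics for the ferromagnetic Potts model. \emph{Random Struct. Algorithms}, 48, 2016.

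\bibitem[BGPZ26]{BGPZ26} A. Blanca, R. Gheissari, H. Park, and X. Zhang. Rapid mixing of Potts Glauber dynamics throughout uniqueness. arXiv:2610.42059, 2026.

\bibitem[CC06]{CC06} M. Chertkov and V. Chernyak. Loop series for discrete statistical models on graphs. \emph{J. Stat. Mech.}, P06009, 2006.

\bibitem[CDF+22]{CDF22} C. Carlson, E. Davies, N. Fraiman, A. Kolla, A. Potukuchi, and C. Yap. Algorithms for the ferromagnetic Potts model on expanders. In \emph{FOCS}, 2022.

\bibitem[CDL+12]{CDL12} P. Cuff, J. Ding, O. Louidor, E. Lubetzky, Y. Peres, and A. Sly. Glauber dynamics for the mean-field Potts model. \emph{J. Stat. Phys.}, 149, 2012.

\bibitem[CGG+23]{CGG23} A. Coja-Oghlan, A. Galanis, L. A. Goldberg, J. B. Ravelomanana, D. \v{S}tefankovi\v{c}, and E. Vigoda. Metastability of the Potts ferromagnet on random regular graphs. \emph{Comm. Math. Phys.}, 401, 2023.

\bibitem[CG\v{S}V21]{CGSV21} Z. Chen, A. Galanis, D. \v{S}tefankovi\v{c}, and E. Vigoda. Rapid mixing for colorings via spectral independence. In \emph{SODA}, 2021.

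\bibitem[Cha07]{Cha07} S. Chatterjee. Stein's method for concentration inequalities. \emph{Probab. Theory Related Fields}, 138, 2007.

\bibitem[CLV20]{CLV20} Z. Chen, K. Liu, and E. Vigoda. Rapid mixing of Glauber dynamics up to uniqueness via contraction. In \emph{FOCS}, 2020.

\bibitem[FGYZ21]{FGYZ21} W. Feng, H. Guo, Y. Yin, and C. Zhang. Rapid mixing from spectral independence beyond the Boolean domain. In \emph{SODA}, 2021. arXiv:2007.08091.

\bibitem[GHM01]{GHM01} H.-O. Georgii, O. H\"aggstr\"om, and C. Maes. The random geometry of equilibrium phases. In \emph{Phase Transitions and Critical Phenomena}, volume 18. Academic Press, 2001.

\bibitem[Gri06]{Gri06} G. Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.

\bibitem[G\v{S}VY16]{GSVY16} A. Galanis, D. \v{S}tefankovi\v{c}, E. Vigoda, and L. Yang. Ferromagnetic Potts model: refined \#BIS-hardness and related results. \emph{SIAM J. Comput.}, 45, 2016.

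\bibitem[H\"ag96]{Hag96} O. H\"aggstr\"om. The random-cluster model on a homogeneous tree. \emph{Probab. Theory Related Fields}, 104, 1996.

\bibitem[LMR+24]{LMR24} K. Liu, S. Mohanty, P. Raghavendra, A. Rajaraman, and D. X. Wu. Locally stationary distributions: a framework for analyzing slow-mixing Markov chains. In \emph{FOCS}, 2024.

\bibitem[LP17]{LP17} D. A. Levin and Y. Peres. \emph{Markov Chains and Mixing Times}. American Mathematical Society, second edition, 2017.

\bibitem[MS13]{MS13} E. Mossel and A. Sly. Exact thresholds for Ising--Gibbs samplers on general graphs. \emph{Ann. Probab.}, 41, 2013.

\bibitem[Pea81]{Pea81} P. A. Pearce. Mean-field bounds on the magnetization for ferromagnetic spin models. \emph{J. Stat. Phys.}, 25, 1981.

\bibitem[Sly08]{Sly08} A. Sly. Uniqueness thresholds on trees versus graphs. \emph{Ann. Appl. Probab.}, 18, 2008.

\bibitem[SWW07]{SWW07} E. Sudderth, M. Wainwright, and A. Willsky. Loop series and Bethe variational bounds in attractive graphical models. In \emph{NIPS}, 2007.

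\bibitem[Wei06]{Wei06} D. Weitz. Counting independent sets up to the tree threshold. In \emph{STOC}, 2006.

\bibitem[Yan26]{Yan26} X. Yang. Glauber dynamics for sampling colorings: rapid mixing above $(1+1/\e)\Delta$ via hidden hard-core models. arXiv:2611.04699, 2026.

\end{thebibliography}

\end{document}
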